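\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Cov}{{\rm Cov}}

\begin{document}
\title{Random-Turn Games and the Average Cost\\ of Deciding a Graph Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{INTRODUCTION.}

\paragraph{Overview.}
A graph on $n$ labeled vertices is hidden from us. We may ask, one pair of vertices at a time, whether the pair is an edge, and we want to learn whether the graph has a given property. In this article a \emph{property} is a nonconstant function $f$ from graphs to $\{0,1\}$ that is unchanged by relabeling the vertices and never decreases when an edge is added. Let $R(f)$ be the expected number of questions that the best errorless randomized algorithm asks on its worst input. A conjecture of Yao \cite{yao77}, also attributed to Karp, says that $R(f)=\Omega(n^2)$ for every property.

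The obvious candidate for a hard input is a random graph. Let $\Delta_p(f)$ be the least expected number of questions needed to determine $f$ on $G(n,p)$. The \emph{threshold} $p_c$ is the value of $p$ at which $\Pr[f=1]=1/2$, and we put $\Delta(f)=\Delta_{p_c}(f)$. Since $R(f)\ge\Delta_p(f)$ for every $p$, the conjecture would follow from its average-case version. We show that this version is false.

Our game terminology comes from Peres, Schramm, Sheffield, and Wilson \cite{pssw}. In their random-turn selection games, a coin decides before each move which of two players claims the next site. They observed that when the players share a strategy, the sites are divided by independent coin tosses, whatever the strategy is. So a game is a query algorithm run on a random input, and the worth of a move is the probability that its site is pivotal. In this language, we design a short game and show that no game can be very short.

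\paragraph{Earlier work.}
Deterministic algorithms need $\Omega(n^2)$ questions in the worst case \cite{rv}. The lower bound on $R(f)$ was raised by Yao \cite{yao91}, King \cite{king}, Hajnal \cite{hajnal}, and Chakrabarti and Khot \cite{ck} to $\Omega(n^{4/3}\log^{1/3}n)$, and very recently by Sun and Wang \cite{sw} to $\Omega(n^{3/2})$. These are worst-case bounds, and they do not bound $\Delta(f)$.

Replacing $f$ by ``the complement graph fails $f$'' if necessary, assume that $p_c\le1/2$. Friedgut, Kahn, and Wigderson \cite{fkw} proved that
\begin{equation}\label{fkw}
\Delta(f)=\Omega\bigl(\min\{n/p_c,\ n^2/\log n\}\bigr),
\end{equation}
which nearly gives the conjecture when $p_c=O(\log n/n)$. O'Donnell, Saks, Schramm, and Servedio \cite{osss} proved that $\Delta(f)=\Omega(n^{4/3}p_c^{-1/3})$. The only symmetry their proof uses is that all pairs look alike. Under that assumption alone the exponent $4/3$ is sharp, by an example of Benjamini, Schramm, and Wilson \cite{bsw}.

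\paragraph{Games on the complete graph.}
Every property defines a selection game. The board is the set of $N=\binom n2$ pairs. Player~I gets each turn with probability $p$, and she wins if her pairs form a graph with $f=1$. Our main example is the following.

\paragraph{Triangle Domination.}
Call two vertices \emph{linked} if they lie in a common triangle, and call the connected components of this relation \emph{clusters}. Player~I wins if her graph has a \emph{dominating} cluster, meaning that every vertex lies in the cluster or has a neighbor in it.

\medskip
The bounds above leave two questions open.
\begin{enumerate}
\item Is $\Delta(f)\ge n^{2-o(1)}$ for every property? Failing that, is there always some $p$ with $\Delta_p(f)\ge n^{2-o(1)}$?
\item At the other extreme, is there a property with $\Delta(f)=n^{4/3+o(1)}$?
\end{enumerate}
The answers are all negative. Triangle Domination can be decided with $O(n^{5/3}\log^5n)$ questions on average for every $p$ (Theorem~\ref{upper}), and every property has $\Delta(f)\ge n^{10/7-o(1)}$ (Theorem~\ref{lower}). We do not determine the exact exponent. Nor do we settle the worst-case conjecture, for which the bound of \cite{sw} is stronger than the one that follows from ours.

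\section{PLAY ON ONE BOARD AND ON TWO.}

Write $x_e=1$ if player~I gets the pair $e$, and $x_e=0$ otherwise. A \emph{strategy}, shared by the two players, selects an unclaimed pair $e_t$ at turn $t$ as a function of the earlier tosses and of an independent random seed. Let $Q_t=\{e_1,\dots,e_t\}$, and let $\F_t$ be generated by the seed and the first $t$ tosses. Thus $e_t$ is $\F_{t-1}$-measurable.

We may toss all the coins in advance, one for each pair, so that $x$ is a sample of $G(n,p)$. The observation of \cite{pssw} then resembles the following standard fact, which is immediate by induction on $t$:
\begin{quote}
\emph{Given $\F_t$, the bits outside $Q_t$ are independent and have their original law.}
\end{quote}
We call these bits \emph{fresh}. The least expected number of turns until the winner is determined is $\Delta_p(f)$.

A pair is \emph{pivotal} for $x$ if changing its bit changes $f(x)$. O'Donnell and Servedio \cite{os} (see also \cite[Section 2.2]{osss}) proved that for monotone $f$ and $p\le1/2$,
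\begin{equation}\label{os}
\sum_e\Pr[e\text{ is pivotal}]\le\sqrt{\Delta_p(f)/p}.
\end{equation}

Now bring in a second board $x'$, obtained from $x$ by resampling each bit independently with probability $\delta$. Write $P_\delta\ph(x)=\E[\ph(x')\mid x]$. The players select the same pair on both boards at each turn, but they look only at $x'$. The next lemma says that what they learn about one board carries over to the other unless they select pivotal pairs. Its proof is the interpolation of \cite{osss}, where the case $\delta=1$ is treated.

\begin{lemma}\label{boards}
Play a strategy for $T$ turns on $x'$, and let $g\in\{0,1\}$ be a guess based on the play. With $q_e(x)=\Pr[e\in Q_T\mid x]$,
\[
\Pr[g\ne f(x)]\le\Pr[g\ne f(x')]+2p\delta\sum_e\E\bigl[q_e(x)\,1_{\{e\text{ is pivotal for }x\}}\bigr].
\]
\end{lemma}

\begin{proof}
Let $z^t$ agree with $x$ on $Q_t$ and with $x'$ elsewhere, so that $z^0=x'$. Condition on the seed and on the first $t$ turns on both boards. The remaining couples $(x_e,x'_e)$ are fresh, so $z^t$ and $x$ have the same conditional law. In particular, $\Pr[g\ne f(z^T)]=\Pr[g\ne f(x)]$.

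We have $f(z^{t-1})\ne f(z^t)$ exactly when $x_{e_t}\ne x'_{e_t}$ and $e_t$ is pivotal for $z^{t-1}$. Given the first $t-1$ turns, these two events are independent. Hence
\[
\Pr[f(z^{t-1})\ne f(z^t)]=2p(1-p)\delta\,\Pr[e_t\text{ is pivotal for }x].
\]
Now sum over $t$.
\end{proof}

From here on $n$ is large and $\ell=\log n$. A quantity is \emph{negligible} if it is $O(n^{-C})$ for every fixed $C$.

\section{RANDOM-TURN TRIANGLE DOMINATION.}

Clusters of triangles are a case of clique percolation \cite{br}, and they become large near $p=n^{-2/3}$. At that density two sizes coincide. A critical cluster has about $n^{2/3}$ vertices, and about $1/p=n^{2/3}$ vertices are needed to dominate the graph. The idea of saving questions by exploring a critical structure comes from \cite{bsw}. Their board has a fixed layer that every witness must cross, which a graph property cannot have. Domination supplies a substitute, since a dominating cluster must meet the closed neighborhood of vertex~$1$.

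\begin{theorem}\label{upper}
Triangle Domination satisfies $\Delta_p(f)=O(n^{5/3}\log^5n)$, uniformly for $p\in[0,1]$. At its threshold, $\Delta(f)=\Omega(n^{5/3})$.
\end{theorem}

\paragraph{The strategy.}
To \emph{scan} a vertex $u$, select all unclaimed pairs containing $u$, and then all unclaimed pairs of neighbors of $u$. This reveals the vertices linked to $u$, and we declare them \emph{reached}. The \emph{roots} are vertex~$1$ and its neighbors.

Start by declaring vertex~$1$ reached. While some reached vertex is unscanned, scan it. When there is none, declare an unreached root reached, and if no such root remains, stop. At that point every cluster containing a root has been scanned in full. We know whether one of them dominates, so the winner is determined.

We analyze the strategy with the usual exploration walk for critical random graphs (see, for example, \cite{np}).

\begin{proof}[Proof of Theorem~\ref{upper}]
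Put $\gamma=\ell^5n^{-1/3}$, and define $p_1$ by $n^2p_1^3=1+\gamma$. Assume first that $p\le p_1$.

Call a graph \emph{tame} if all degrees are at most $2n^{1/3}$ and each vertex is linked to at most $L=3\ell^2$ others. The degree condition fails with negligible probability, by Chernoff's bound. With $k=\lceil\ell\rceil$, the probability that some two vertices have $k$ common neighbors is at most $n^2(np^2)^k$. The probability that some neighborhood contains $k$ disjoint edges is at most $n(n^2p^3)^k/k!$. Both are negligible. When neither event occurs, a maximal matching in the neighborhood of $u$ shows that $u$ is linked to at most $2\ell(1+\ell)\le L$ vertices. Thus $x$ is tame except with negligible probability.

By Doob's maximal inequality we may also assume, at negligible cost, that before every scan the conditional probability that $x$ is not tame is at most $n^{-2}$.

Let $Y_t$ be the number of vertices newly reached in the $t$th scan, and let $S_t=\sum_{i\le t}(Y_i-1)$. After $t$ scans the number of reached but unscanned vertices is
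\begin{equation}\label{queue}
S_t+\#\{\text{roots used as starting points so far}\}.
\end{equation}
Let $m_t$ be the conditional mean of $\min(Y_t,L)$ given the earlier scans. It is within $1/n$ of the conditional mean of $Y_t$. By Azuma's inequality, except with negligible probability,
\begin{equation}\label{azuma}
\Bigl|S_t-\sum_{i\le t}(m_i-1)\Bigr|\le3\ell^3\sqrt t\qquad\text{after every scan } t.
\end{equation}

\emph{The game is short.}
Suppose that the $t$th scan, at $u$, reaches a new vertex $y$ through a triangle $uyz$. Then $z$ was unscanned, for otherwise $y$ would have been reached already. A claimed pair of unscanned vertices lies in the neighborhood of a scanned vertex, so if it is an edge, both its ends have been reached. Hence $uy$ and $yz$ were fresh. The pair $uz$ was either fresh or known to join linked vertices. It follows that
\[
m_t\le(n-t)^2p^3+Lnp^2\le1+2\gamma-t/n.
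\]
If there were $t=\lceil8\gamma n\rceil$ scans, then \eqref{azuma} would give
\[
S_t\le2\gamma t-\frac{t^2}{2n}+3\ell^3\sqrt t\le-\gamma t\le-8\ell^{10}n^{1/3}.
\]
There are at most $2n^{1/3}+1$ roots, so \eqref{queue} would be negative. Each scan in a tame graph takes at most $2n$ turns, and no game takes more than $N$. Thus the expected length is $O(\gamma n^2)=O(n^{5/3}\ell^5)$.

\emph{Player~I wins at $p=p_1$.}
For this step only, let every vertex be a root. Then \eqref{queue} and \eqref{azuma} still hold. Consider the $t$th scan, at $u$, where $t\le2\ell^2n^{2/3}$. At most $(L+1)t$ vertices have been reached, and each unscanned vertex is in at most $t+4n^{2/3}$ claimed pairs. So all but $O(\ell^4n^{2/3})$ vertices $y$ are unreached and have $uy$ fresh. For each such $y$ there are $r=n-O(\ell^2n^{2/3})$ vertices $z$ with $uz$ and $yz$ both fresh. The scan reaches $y$ with probability at least $p\bigl(1-(1-p^2)^r\bigr)\ge rp^3(1-np^2)$. Therefore
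\[
m_t\ge(1+\gamma)\bigl(1-O(\ell^4n^{-1/3})\bigr)\ge1+\gamma/2.
\]
By \eqref{azuma}, $S_t>0$ for $n^{2/3}\le t\le2\ell^2n^{2/3}$. No new root is used during this period, so some cluster has at least $\ell^2n^{2/3}$ vertices.

Except with negligible probability, every cluster of this size dominates. Indeed, a cluster that omits $y$ is also a cluster of the graph with $y$ deleted. That graph has at most $n$ clusters and is independent of the pairs at $y$. The chance that $y$ has no neighbor in a given set of at least $\ell^2n^{2/3}$ vertices is at most $e^{-\ell^2}$. So $\Pr[f=0]$ is negligible at $p_1$.

\emph{Larger $p$.}
If $p>p_1$, use the seed to disregard each edge with probability $1-p_1/p$, and play the strategy on the remaining graph, which is $G(n,p_1)$. If it has a dominating cluster, then $f(x)=1$ by monotonicity. Otherwise, which happens with negligible probability, play out the whole board.

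Finally, $p_c\le p_1$, so \eqref{fkw} gives $\Delta(f)=\Omega(n^{5/3})$.
\end{proof}

\noindent\textbf{Remark.}
The theorem shows that the term $n/p_c$ in \eqref{fkw} can be sharp up to logarithms even when it is far below $n^2$. In the worst case, however, Triangle Domination is hard. A balanced complete bipartite graph has no dominating cluster, and adding any one missing edge creates one. Hence $R(f)=\Omega(n^2)$.

\section{WHAT A SHORT GAME CANNOT FIND.}

To use Lemma~\ref{boards} we must show that the players cannot home in on particular pairs. In this section a strategy lasts exactly $T\ge n$ turns and is \emph{symmetric}: the joint law of $(x,e_1,\dots,e_T)$ is invariant under relabeling. Put $Q=Q_T$ and $\theta=T/N$, so that each pair is selected with probability $\theta$. We assume that $\sqrt\theta\le p\le1/2$, which implies $np\ge\sqrt n$.

Let $\chi_a=(x_a-p)/\sqrt{p(1-p)}$. The products $\chi_S=\prod_{a\in S}\chi_a$ form an orthonormal basis. We write
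\[
\ph=\sum_S\hat\ph(S)\chi_S,\qquad \|\ph\|^2=\E\ph^2,\qquad
\partial_F\ph=\sum_{S\supseteq F}\hat\ph(S)\chi_{S\setminus F}.
\]
If $|\ph|\le1$, then $|\partial_F\ph|\le1$. We say that $\ph$ is \emph{nearly of degree $d$} if $\sum_{|S|>d}\hat\ph(S)^2$ is negligible. Put $W_a=1+\chi_a^2$, and note that $W_a\le1/p$, $\E W_a=2$, and $\E W_a^2\le2/p$.

The notation $A\lesssim B$ means that $A\le\ell^{O(1)}B+\eta$, where $\eta\ge0$ has negligible expectation. Such inequalities may be multiplied by polynomially bounded nonnegative random variables and summed over polynomially many indices.

\begin{prop}\label{main}
Let $d$ be a positive integer with $d^4\theta\le p^2$. Let $\ph$ be nearly of degree $d$, with $|\ph|\le1$.
\begin{enumerate}
\item[(a)] If $g\in[0,1]$ is $\F_T$-measurable, then $|\Cov(g,\ph)|\lesssim d\sqrt\theta$.
\item[(b)] If $\ph$ does not depend on $x_e$, then $\E[1_{\{e\in Q\}}\ph^2]\lesssim\theta\,\E\ph^2$.
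\end{enumerate}
\end{prop}

Part (a) is a form of the revealment theorem of Schramm and Steif \cite{ss}. Part (b) says that reweighting the board by $\ph^2$ hardly helps the players to find $e$. It rests on a fact about graphs that fails for general transitive boards: two disjoint pairs are both selected with probability $O(\theta^2)$. Pairs that share a vertex may well be selected together, so we deal with those first.

\paragraph{The pairs at one vertex.}
For a function $h$ and a pair $b$, let
\[
h_b=\sum_{t\le T}1_{\{e_t=b\}}\,\E[h\mid\F_{t-1}].
\]

\begin{lemma}\label{star}
Let $b=wy$, and let $h\in[0,1]$ depend only on the pairs at $w$ other than $b$. Then $\E h_b\lesssim\theta\,\E h$. If $a=zz'$ is disjoint from $b$, and $h$ does not depend on $i$ of the two pairs $wz,wz'$, then
\[
\E[1_{\{a\in Q\}}W_bh_b]\lesssim p^{\,i-2}\theta^2\,\E h.
\]
\end{lemma}

\begin{proof}
Let $K=\deg w-x_b$. Call $k$ \emph{typical} if $|k-np|\le\ell\sqrt{np}$. The other values have negligible total probability.

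We have $\E h_b=\E[1_{\{b\in Q\}}h]$. Averaging $h$ over the permutations that fix $w$ and $y$ changes neither this quantity nor $\E h$, and it makes $h$ a function of $K$. So it suffices to show that $\Pr[b\in Q\mid K=k]\lesssim\theta$ for typical $k$. Let $D$ be the number of pairs of $Q$ at $w$. Neither $K$ nor the event $b\in Q$ depends on $x_b$, so
\[
\Pr[b\in Q\mid K=k]=\Pr[b\in Q\mid\deg w=k,\ x_b=0]\le\frac{3\,\E[D\mid\deg w=k]}{n-1}.
\]

Continue the game until the board is full. Let $m=\lfloor n/\ell^4\rfloor$ and $D'=\min(D,m)$, and let $s$ be the number of edges among the first $m$ pairs selected at $w$. Once these $m$ pairs have been claimed, $D'$ and $s$ are known and the other pairs at $w$ are fresh. Thus
\[
\frac{\Pr[\deg w=k\mid D',s]}{\Pr[\deg w=k]}
=\frac{\Pr[{\rm Bin}(n-1-m,p)=k-s]}{\Pr[{\rm Bin}(n-1,p)=k]}.
\]
If $|s-mp|\le\ell\sqrt{mp}$, the de Moivre--Laplace local limit theorem bounds this ratio by $(1+o(1))\exp\bigl(O(\ell^2\sqrt{m/n})\bigr)=O(1)$. Given $\deg w=k$, the variable $s$ is hypergeometric with mean $mp+O(\sqrt{mp})$, so its other values have negligible conditional probability. Since $D\le(n/m)D'$, we get $\E[D\mid\deg w=k]\lesssim\E D=(n-1)\theta$. This proves the first claim.

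For the second, average $h$ over the permutations that fix $w,y,z,z'$. Then $h$ is a function of $K'=K-x_{wz}-x_{wz'}$ and of $2-i$ further bits. Its maximum $\bar h(K')$ over those bits satisfies $\E\bar h(K')\le p^{\,i-2}\E h$. Extending $\bar h$ by zero, we have
\[
h\le h^*:=\bar h(K)+\bar h(K-1)+\bar h(K-2).
\]
The local limit theorem gives $\Pr[K=k+j]\le2\Pr[K'=k]$ for typical $k$ and $0\le j\le2$. Hence $\E h^*\lesssim p^{\,i-2}\E h$.

By symmetry, $\E[1_{\{a\in Q\}}W_bh^*_b]$ is the same for all $\binom{n-2}2$ pairs $a$ disjoint from $b$. The sum over these pairs is at most $T\,\E[W_bh^*_b]=2T\,\E h^*_b$. Now apply the first claim to $h^*/3$.
\end{proof}

\paragraph{Sorting the Fourier expansion by what has been played.}
For a function $\mu$ on sets of pairs, define a random function of a dummy board $\xi$ by
\[
X_t[\mu,\ph](\xi)=\sum_S\mu(S\cap Q_t)\,\hat\ph(S)\,\chi_{S\cap Q_t}(x)\,\chi_{S\setminus Q_t}(\xi).
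\]
Norms are taken in $\xi$. By freshness, $\|X_t\|^2=\E[X_t(x)^2\mid\F_t]$. Put
\[
V_a[\mu,\ph]=\sum_{t\le T}1_{\{e_t=a\}}\|X_{t-1}[\mu,\ph]\|^2,
\qquad \mu^b(H)=\mu(H\cup\{b\}).
\]

When $\mu(H)=1_{\{H\subseteq A\}}$, we obtain $X_t$ from $\ph$ by averaging over the bits in $Q_t\setminus A$ and substituting the actual bits on $Q_t\cap A$. Therefore $|X_t|\le\max|\ph|$, and Jensen's inequality gives
\begin{equation}\label{jensen}
\|X_t[\mu,\ph]\|^2\le\E[h\mid\F_t],\qquad\text{where } h=\E[\ph^2\mid x_a,\ a\in A].
\end{equation}
We write $\sigma_w$ for this $\mu$ when $A$ is the set of pairs at $w$, and $\nu$ when $A$ is empty.

Call $\mu$ \emph{admissible} if it is a linear combination of such indicators whose coefficients have polynomially bounded absolute sum. Then $X_t[\mu,\cdot]$ increases the maximum norm and the mean square norm by at most polynomial factors, and $\mu^b$ is admissible too. By inclusion--exclusion, every polynomially bounded function supported on sets of size at most three is admissible. Every $\mu$ used below is a sum of some of the $\sigma_w$ and one such function, or is derived from one by the operations $\mu\mapsto\mu^b$.

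The next lemma lets us \emph{peel} one pair off $\mu$. Level-by-level martingale estimates in a similar spirit appear in \cite{gtw}.

\begin{lemma}\label{peel}
If $\mu$ is admissible and $|\ph|\le1$, then
\[
V_a[\mu,\ph]\lesssim1_{\{a\in Q\}}\Bigl(\mu(\emptyset)^2\|\ph\|^2+\sum_bW_b\,V_b[\mu^b,\partial_b\ph]\Bigr).
\]
\end{lemma}

\begin{proof}
Let $Z_s=X_{s-1}[\mu^{e_s},\partial_{e_s}\ph]$, and put
\[
M_t=\sum_{s\le t}\chi_{e_s}(x)Z_s,\qquad U_t=\sum_{s\le t}W_{e_s}Z_s^2 .
\]
Group the sets $S$ according to the last selected pair of $S\cap Q_t$. This shows that $X_t[\mu,\ph]$ is the average of $\mu(\emptyset)\ph+M_t$ over the coordinates of $\xi$ in $Q_t$. Hence $\|X_t\|^2\le2\mu(\emptyset)^2\|\ph\|^2+2\|M_t\|^2$.

Fix $\xi$. Then $M_t$ is a real martingale. Since $e^{r-r^2/2}\le1+r+r^2/2$ for all real $r$, the process $\exp(\lambda M_t-\lambda^2U_t/2)$ is a supermartingale for every real $\lambda$, as in \cite{bt}. Apply the maximal inequality with $\lambda=\pm2^j$ for $|j|\le n$. Outside an event of probability $(4n+2)e^{-\ell^2}$, we have $|M_t|\le2^{-j}\ell^2+2^{j-1}U_t$ for all such $j$ and all $t$.

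Both $M_t$ and $U_t$ are polynomially bounded. So we can take $2^j$ within a factor of two of $\ell/\sqrt{U_t+2^{-n}}$, and the exceptional event contributes negligibly. We conclude that $\max_tM_t^2\lesssim U_T$, uniformly in $\xi$. The average of $U_T$ over $\xi$ is $\sum_bW_bV_b[\mu^b,\partial_b\ph]$.
\end{proof}

A set of pairs is \emph{intersecting} if no two of its members are disjoint. Such a set is a star (possibly empty) or a triangle. Let $\iota$ be the indicator of the intersecting sets. Then $\omega_a=\iota-\iota^a$ is the indicator of the intersecting sets that contain a pair disjoint from $a$.

\begin{lemma}\label{two}
If $|\psi|\le1$ and $\psi$ does not depend on $x_a$, then
\[
\E V_a[\omega_a,\psi]\lesssim(\theta/p)^2\sum_S|S|^2\hat\psi(S)^2.
\]
\end{lemma}

\begin{proof}
Let $a=zz'$. At the cost of a factor of two, we may treat the triangles and the stars in $\omega_a$ separately. Terms in which $a$ is peeled, or in which a pair is peeled twice, vanish.

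For the triangles, peel three times and use \eqref{jensen} with $A$ empty. The resulting terms are
\[
1_{\{F\cup\{a\}\subseteq Q\}}\Bigl(\prod_{c\in F}W_c\Bigr)\|\partial_F\psi\|^2,
\]
where $F$ is a triangle containing a pair $b$ disjoint from $a$. Bound the two weights other than $W_b$ by $1/p$. By symmetry, $\E[1_{\{a,b\in Q\}}W_b]\le2\theta T/\binom{n-2}2=O(\theta^2)$. A set $S$ contains at most $|S|^2$ triangles, so these terms obey the stated bound.

For the stars, peel until the pair $b$ just peeled is disjoint from $a$. Before that happens, the current $\mu$ vanishes at $\emptyset$. It vanishes identically unless the pairs peeled so far are among $wz,wz'$ for a single vertex $w\notin a$, which must be the center of the star. Thus $b$ is preceded by $i\le2$ pairs. Let $F$ consist of these pairs and $b$, and write $b=wy$.

If $i\ge1$, the remaining $\mu$ is $\sigma_w$. By \eqref{jensen}, the term is at most $p^{-i}1_{\{a\in Q\}}W_bh_b$, where $h$ is the conditional expectation of $(\partial_F\psi)^2$ given the pairs at $w$. This $h$ does not depend on the bits of $F$. By Lemma~\ref{star}, the term has expectation
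\[
\lesssim(\theta/p)^2\|\partial_F\psi\|^2\le(\theta/p)^2\|\partial_b\psi\|^2.
\]
If $i=0$, the remaining $\mu$ equals $\sigma_w+\sigma_y-\nu$ on sets not containing $b$. The same bound applies to each of the three summands, with $h$ constant in the case of $\nu$. Each $b$ arises boundedly many times, and $\sum_b\|\partial_b\psi\|^2=\sum_S|S|\hat\psi(S)^2$.
\end{proof}

The last ingredient is the orthogonality argument of \cite{ss}.

\begin{lemma}\label{orth}
Let $\mu$ be admissible with $\mu(\emptyset)=1$, and let $\ph$ be as in Proposition~\ref{main}. If $\tau\le T$ is a random time such that $\{t\le\tau\}\in\F_{t-1}$ for all $t\ge1$, then
\[
\E\bigl(\ph(x)-X_\tau[\mu,\ph](x)\bigr)^2\lesssim d\sum_a\E V_a[\mu-\mu^a,\partial_a\ph].
\]
\end{lemma}

\begin{proof}
By admissibility, discarding the terms of $\ph$ with $|S|>d$ changes both sides negligibly. Since $X_0=\ph$, telescoping gives
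\[
\ph(x)-X_\tau[\mu,\ph](x)=\sum_{t\le T}\chi_{e_t}(x)Z_t(x),\qquad
Z_t=1_{\{t\le\tau\}}X_{t-1}[\mu-\mu^{e_t},\partial_{e_t}\ph].
\]
Here $Z_t$ is an $\F_{t-1}$-measurable polynomial of degree less than $d$ in the variables $\chi_a$ with $a\notin Q_t$. Let $Z_{t,k}$ be its homogeneous part of degree $k$.

For fixed $k$, the terms $\chi_{e_t}(x)Z_{t,k}(x)$ are orthogonal. Indeed, given $\F_{t-1}$, the $t$th term is homogeneous of degree $k+1$ in the fresh variables, while each earlier term has degree at most $k$ in them. Applying Cauchy--Schwarz to the $d$ values of $k$ gives the bound $d\sum_t\E\|Z_t\|^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
For (a), take $\mu=\nu$ and $\tau=T$ in Lemma~\ref{orth}. We have $\nu^a=0$, and \eqref{jensen} gives $\E V_a[\nu,\partial_a\ph]\le\theta\|\partial_a\ph\|^2$. So the mean square of $\ph(x)-X_T[\nu,\ph](x)$ is $\lesssim d^2\theta$. Given $\F_T$, the conditional mean of $X_T[\nu,\ph](x)$ is the constant $\hat\ph(\emptyset)$, so this variable is uncorrelated with $g$. Cauchy--Schwarz proves (a).

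For (b), let $e=uv$. Take $\mu=\iota$, and let $\tau$ be the number of turns before $e$ is selected, with $\tau=T$ if $e\notin Q$. Lemmas~\ref{orth} and~\ref{two} give
\begin{align*}
\E[1_{\{e\in Q\}}\ph^2]
&\lesssim\E V_e[\iota,\ph]+d\,(\theta/p)^2\sum_S|S|^3\hat\ph(S)^2\\
&\lesssim\E V_e[\iota,\ph]+\theta\|\ph\|^2,
\end{align*}
because $d^4\theta\le p^2$. On sets not containing $e$ we have
\[
\iota=\omega_e+\sigma_u+\sigma_v-\nu+\kappa,
\]
where $\kappa$ is the indicator of the sets of the form $\{uw,vw\}$. Lemma~\ref{two} gives $\E V_e[\omega_e,\ph]\lesssim\theta\|\ph\|^2$. The same bound for $\sigma_u$, $\sigma_v$, and $\nu$ follows from \eqref{jensen} and the first claim of Lemma~\ref{star}.

Peeling $\kappa$ twice gives
\[
\E V_e[\kappa,\ph]\lesssim\rho\sum_{w\ne u,v}\|\partial_{\{uw,vw\}}\ph\|^2\lesssim\rho\,d\,\|\ph\|^2,
\]
where $\rho=\E[1_{\{uv,uw,vw\in Q\}}W_{uw}W_{vw}]$ is the same for all triples of distinct vertices. Let $B$ be the adjacency matrix of the graph $Q$, and let $C$ be the symmetric matrix with entries $1_{\{a\in Q\}}W_a$ and zero diagonal. By Cauchy--Schwarz and freshness,
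\[
n(n-1)(n-2)\rho=\E\,{\rm tr}(BC^2)\le\sqrt{2T}\;\E\,{\rm tr}(C^2)\le\sqrt{2T}\cdot4T/p.
\]
Hence $\rho d=O(d\theta^{3/2}/p)=O(\theta)$, which completes the proof.
\end{proof}

\section{EVERY GAME IS LONG.}

\begin{theorem}\label{lower}
For every $\eps>0$ and all sufficiently large $n$, every property of $n$-vertex graphs satisfies $\Delta(f)\ge n^{10/7-\eps}$.
\end{theorem}

We shall apply Proposition~\ref{main} to powers of the functions $q_e$ of Lemma~\ref{boards}. So we first check that the noise between the two boards controls their degree.

\begin{lemma}\label{powers}
Fix $\eps>0$ and a positive integer $j$. If $0\le\psi\le1$, $q=P_\delta\psi$, and $d\ge n^{2\eps}/\delta$, then $q^j$ is nearly of degree $d$.
\end{lemma}

\begin{proof}
Fix $m$. Form disjoint random sets $B_1,\dots,B_m$ by placing each pair, independently of the other pairs, in $B_i$ with probability $\beta=\delta n^{-\eps}$ for each $i$, and otherwise in none of them. Let $\xi$ be an independent copy of $x$. For $I\subseteq[m]$, let $x^I$ agree with $\xi$ on $\bigcup_{i\in I}B_i$ and with $x$ elsewhere. Put $\nabla_J\ph=\sum_{I\subseteq J}(-1)^{|I|}\ph(x^I)$. By orthogonality,
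\begin{equation}\label{diff}
\E(\nabla_J\ph)^2=2^{|J|}\sum_S\hat\ph(S)^2\Pr[S\text{ meets }B_i\text{ for all }i\in J].
\end{equation}
The probability is at most $(\beta|S|)^{|J|}$, and $\hat q(S)=(1-\delta)^{|S|}\hat\psi(S)$. Hence $\E(\nabla_Jq)^2=O(n^{-\eps|J|})$.

The product rule for differences writes $\nabla_{[m]}(q^j)$ as a sum of $j^m$ products. The factors of each product have the laws of $\nabla_{J_1}q,\dots,\nabla_{J_j}q$ for some partition $J_1,\dots,J_j$ of $[m]$. One part has size at least $m/j$, and every factor is bounded by $2^m$. Thus $\E(\nabla_{[m]}(q^j))^2=O(n^{-\eps m/j})$.

A set with $|S|>d$ meets every $B_i$ with probability $1-o(1)$. So by \eqref{diff}, the Fourier weight of $q^j$ above degree $d$ is $O(n^{-\eps m/j})$, and $m$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
We may assume that $p=p_c\le1/2$ and that $\Delta(f)\le n^{3/2}$. Put $T=\max(n,\lceil8\Delta(f)\rceil)$ and $\theta=T/N$. Take a strategy attaining $\Delta(f)$, shorten or extend it to exactly $T$ turns, and make it symmetric by a uniformly random relabeling. Let $g$ be the value of $f$ if that has been determined, and $0$ otherwise.

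Play this strategy on $x'$. By Markov's inequality, $\Pr[g\ne f(x')]\le1/8$. Since $\E f=1/2$, Lemma~\ref{boards} becomes
\begin{equation}\label{final}
\tfrac38-2\,\Cov(g,f(x))\le2p\delta\sum_e\E\bigl[q_e1_{\{e\text{ is pivotal}\}}\bigr].
\end{equation}
We claim that
\begin{equation}\label{goal}
n^{3\eps}\,\theta^{5/4}\sqrt T=\Omega(1).
\end{equation}

If $p^2\le n^{12\eps}\theta$, take $\delta=1$. Then the covariance vanishes and $q_e=\theta$. By \eqref{os}, $3/8\le2\theta\sqrt{pT}$, which gives \eqref{goal}.

Otherwise, take $d=\lfloor(p^2/\theta)^{1/4}\rfloor$ and $\delta=n^{2\eps}/d\le1$. By Lemma~\ref{powers} and Proposition~\ref{main}(a),
\[
|\Cov(g,f(x))|=|\Cov(g,P_\delta f(x'))|\lesssim d\sqrt\theta\le\theta^{1/4},
\]
so the left side of \eqref{final} is $3/8-o(1)$.

Now count the resampling as part of the seed. The play then becomes a symmetric strategy on the board $x$, and it selects $e$ with conditional probability $q_e(x)$. The function $q_e$ has mean $\theta$ and does not depend on $x_e$. It equals $P_\delta\psi$, where $\psi(x')=\Pr[e\in Q\mid x']$. Fix $j=\lceil3/\eps\rceil$ and apply Proposition~\ref{main}(b) to $\ph=q_e^j$, as Lemma~\ref{powers} permits. This gives
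\[
\E q_e^{2j+1}\lesssim\theta\,\E q_e^{2j}.
\]
The negligible error can be absorbed, since $\E q_e^{2j}\ge\theta^{2j}$. Jensen's inequality then yields $(\E q_e^{2j})^{1/(2j)}\le\ell^{O(1)}\theta$, and so $\Pr[q_e>n^\eps\theta]\le n^{-3}$. Substituting this and \eqref{os} into \eqref{final}, we obtain
\[
\tfrac38-o(1)\le2\delta n^\eps\theta\sqrt{pT}\le4n^{3\eps}\theta^{5/4}\sqrt T,
\]
which is \eqref{goal} again.

Since $\theta=T/N$, \eqref{goal} says that $T^{7/4}=\Omega(n^{5/2-3\eps})$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{OPEN PROBLEMS.}

The smallest possible value of $\Delta(f)$ lies between $n^{10/7-o(1)}$ and $n^{5/3+o(1)}$, and we suspect that the upper exponent is correct. Any lower exponent above $3/2$ would also improve the worst-case bound of \cite{sw}. The factor $p^{-2}$ in Lemma~\ref{star} is the first obstacle to extending our argument. It reflects the fact that once $p^2<\theta$, the players have time to claim every pair inside a neighborhood.

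We do not know whether the term $n/p_c$ in \eqref{fkw} is sharp for all thresholds between $1/n$ and $n^{-2/3}$. Nor do we know how long Triangle Domination lasts under optimal play, in which both players always select the pair most likely to be pivotal. Finally, our results leave open whether $R(f)=\Omega(n^2)$. By Theorem~\ref{upper}, a proof would have to use hard inputs other than $G(n,p)$.

\end{document}
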